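# Triangulations of polynomial thickness for all smooth manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Riemannian $k$-manifold has arbitrarily fine triangulations in which every simplex has aspect ratio $O(k^5)$. The bounds previously known for general manifolds grow at least exponentially in $k$. As a consequence, a closed $k$-submanifold of any Euclidean space has inscribed triangulations with edge length at most $\varepsilon$ times the local feature size and normal error $O(k^6\varepsilon)$. This determines the worst-case number of simplices needed for a small normal error $\theta$: it is $k^{\Theta(k)}\theta^{-k}\int \mathrm{lfs}^{-k}$. The proof replaces the usual perturbation argument by stable homotopy theory and a lossless method of cutting cubulations.

## 1. Introduction

Khoury and Shewchuk [KS] ask how well a triangulation approximates a smooth manifold. Their bound on the interpolation error is sharp for simplices of every dimension, but their bounds on the normal error cover only triangles.

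The obstacle in higher dimensions is the *sliver*, a nearly flat simplex whose affine hull can be far from tangent. Call the diameter of a simplex divided by its smallest altitude its *aspect ratio*. Its reciprocal is the *thickness*. An inscribed $k$-simplex with aspect ratio $\alpha$ and diameter $\varepsilon\cdot\mathrm{lfs}$ has normal error $O(k\alpha\varepsilon)$, by an estimate going back to Whitney [W]. Here $\mathrm{lfs}$ is the distance to the medial axis. The underlying question is therefore:

> How small can the aspect ratio of **every** simplex be made in a fine triangulation of an arbitrary $k$-manifold?

### Previous results

- Thick triangulations go back to Whitney [W] and Cheeger, Müller and Schrader [CMS]. Boissonnat, Kachanovich and Wintraecken [BKW] made Whitney's constants explicit. These depend on the ambient dimension.
- Slivers can be removed by weighting or perturbing sample points [CDR, BGh, BDG1, BDG2]. For Riemannian manifolds, Boissonnat, Dyer and Ghosh [BDG2] obtain Delaunay triangulations with aspect ratio $2^{O(k^3)}$.
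- Flat space has triangulations of polynomial aspect ratio, such as those of Freudenthal and Coxeter [CKW].
- Level sets of maps $\mathbb R^d\to\mathbb R^{d-k}$ have piecewise linear approximations with polynomial sampling conditions [BW]. This requires a trivial normal bundle, and the cells need not be thick.

To my knowledge, every published aspect ratio bound for general manifolds is at least exponential in $k$, even for arbitrarily fine meshes. Perturbation arguments lose this much because each vertex must avoid exponentially many degenerate positions.

### New results

Throughout, $C$ and $c$ denote positive absolute constants, and manifolds are $C^\infty$.

**Theorem A.** *Let $(M,g)$ be a closed Riemannian manifold of dimension $k\ge1$. For every sufficiently small $h>0$ there is a smooth triangulation $f:|K|\to M$ with the following property. Each $k$-simplex, measured in the inner product $f^*g$ at any of its points, has diameter at most $h$ and all altitudes at least $h/(Ck^5)$.*

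In particular, $M$ is $O(k^6)$-bi-Lipschitz to a complex of regular simplices of edge length $h$.

**Theorem B.** *Let $M\subset\mathbb R^d$ be a closed $k$-dimensional submanifold with nearest-point map $\nu$. For every sufficiently small $\varepsilon>0$ there is an embedded simplicial complex with vertices on $M$ that $\nu$ maps homeomorphically onto $M$, and that has the following properties. Here $\sigma$ is any $k$-simplex, $v$ is a vertex of $\sigma$, and $x\in\sigma$.*

1. *The diameter of $\sigma$ is at most $\varepsilon\,\mathrm{lfs}(v)$, and its altitudes are at least $\varepsilon\,\mathrm{lfs}(v)/(Ck^5)$.*
2. *$|x-\nu(x)|\le\varepsilon^2\,\mathrm{lfs}(v)$.*
3. *$\angle(\operatorname{aff}\sigma,T_{\nu(x)}M)\le Ck^6\varepsilon$.*
4. *There are at most $(Ck^6/\varepsilon)^k\int_M\mathrm{lfs}^{-k}$ simplices of dimension $k$.*

**Corollary C.** *For all sufficiently small $\theta$, an inscribed triangulation of $M$ achieves normal error at most $\theta$ with at most $(Ck^{12}/\theta)^k\int_M\mathrm{lfs}^{-k}$ simplices of dimension $k$. The round sphere requires at least $(ck/\theta)^k\int_M\mathrm{lfs}^{-k}$.*

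The dimensional constant is thus $2^{\Theta(k\log k)}$. An aspect ratio of $2^{O(k^3)}$ gives $2^{O(k^4)}$.

These are existence theorems for fine meshes. Unlike the results of [BDG2], they give no explicit threshold for the mesh size, and the threshold may depend on $M$. The vertices are not prescribed, and the triangulations need not be Delaunay. I have not optimized the exponents.

### Plan of the proof

Section 2 defines a metric-free measure of the quality of the corners of a cubulation. The proof then has three steps.

1. A good cubulation can be cut by a hypersurface with **no** loss of quality (Section 3).
2. For some large $m$, the manifold $M\times\mathbb R^m$ has a good cubulation near $M$ (Section 4). The reason is that, in a stable sense, every vector bundle is built from plane bundles. Cutting $m$ times gives a good cubulation of $M$.
3. A good cubulation can be refined to a thick triangulation for any metric (Sections 5 and 6).

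The main external tools are Haefliger's classification theorem, the Barratt–Priddy–Quillen–Segal theorem and the Becker–Gottlieb transfer. They are stated where they are used.

## 2. The quality of a corner

Fix $k$. A *cone* in a real vector space will mean the positive span of a basis $v_1,\dots,v_r$. Write $v_i^*$ for the dual basis. Given an inner product, $|v_i||v_i^*|$ is the norm of the projection $v_i\otimes v_i^*$, so it does not depend on how the generators are scaled. For a finite family $\mathcal F$ of cones, put

$$q(\mathcal F)=\inf_{\text{inner products}}\ \max_{\text{cones in }\mathcal F}\ \max_i\,|v_i||v_i^*|,$$

with $q=0$ in dimension zero. One inner product must serve all the cones. The number $q$ is invariant under linear isomorphisms.

**Lemma 1.**

*(a) Suppose that, for each cone of $\mathcal F$, the subspace $U$ is spanned by some of its generators. Then $q(\mathcal F)\le\max\{q(\mathcal F\cap U),q(\mathcal F/U)\}$.*

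*(b) Let $g_0$ and $g_1=g_0(S\cdot,\cdot)$ be inner products, and put $g_s=g_0(S^s\cdot,\cdot)$ for $0\le s\le1$. If a vector $v$ and a covector $\beta$ satisfy $|v||\beta|<D$ in both $g_0$ and $g_1$, they do so in $g_s$.*

*Proof.* (a) Each projection $v_i\otimes v_i^*$ preserves $U$. On $U$, and on the quotient, it induces either zero or a projection belonging to the induced cone. Choose nearly optimal inner products on these two spaces, and identify the quotient with a complement $U'$. In the norm $(t^2|u|^2+|u'|^2)^{1/2}$, the off-diagonal blocks $U'\to U$ tend to zero as $t\to0$.

(b) Diagonalize $S$. Hölder's inequality gives $|v|_s\le|v|_0^{1-s}|v|_1^s$, and likewise for $\beta$. ∎

A *cell complex in* an $N$-manifold $W$ is a finite, pure $N$-dimensional complex of simple convex polytopes, with an injective map to $W$ that is a smooth embedding on each closed cell. It need not cover $W$.

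Let $x$ lie in the relative interior of a cell $F$. The *normal fan* at $x$ consists of the tangent cones of the $N$-cells containing $x$, taken in $T_xW/T_xF$. The complex is **$D$-good** if every normal fan of dimension at most $k$ has $q<D$.

Write $I=[0,1]$. A *cubulation* is a cell complex $\varphi:X\to W$ in which $X$ is a subcomplex of some cube $I^V$. In a cube of $X$ we write $e_j=\partial/\partial x_j$.

**Lemma 2.** *Let $D\ge2$. A $D$-good cell complex that is a subcomplex of a product of simplices and a cube has a subdivision that is a $D$-good cubulation.*

*Proof.* In barycentric coordinates, the map $t\mapsto t/\max_it_i$ identifies a simplex with the union of the faces $\{y_i=1\}$ of a cube. Apply it to each simplex factor.

Let $x$ lie in the relative interior of an old cell $F$. Each new top-dimensional cube containing $x$ meets $F$ in a face of dimension $\dim F$. So Lemma 1(a) applies to the image of $T_xF$ in the new normal space, and the quotient fan is the old normal fan.

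The fan within $F$ is a product over the simplex factors. In one factor, let $J$ be the set of indices at which $t_i$ is maximal. In logarithmic coordinates, the cones are $\{z_i\ge z_j\text{ for all }j\in J\}$ in $\mathbb R^J/\mathbb R(1,\dots,1)$. Their generators are negatives of standard basis vectors, with dual forms $z_i-z_j$. Hence $q\le\sqrt2$, and Lemma 1(a) finishes the proof. ∎

## 3. Cutting without loss

**Proposition 3.** *Let $D\ge4k$, let $\varphi:X\to W$ be a $D$-good cubulation, and let $f:W\to\mathbb R$ be a submersion. For almost every $t$, there is a $D$-good cubulation in the hypersurface $f^{-1}(t)$ with image $\varphi(X)\cap f^{-1}(t)$.*

The idea is to protect the old corners by collars, so that new corners arise only in directions tangent to the old faces.

*Proof.* Extend $f\circ\varphi$ to a smooth function on $I^V$, one face at a time. For this, note that a function on the boundary of a cube, smooth on each facet, is extended by the operator $1-\prod_j(1-P_j)$, where $P_j$ interpolates linearly between the facets $x_j=0$ and $x_j=1$.

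By Sard's theorem, almost every $t$ is a regular value on every face. Subtract $t$, call the resulting function $u$, and put $Z=u^{-1}(0)$.

**Step 1: a flow.** Let $s\ge0$ be a smooth cutoff supported in $(0,1)$, and put
$$v=\sum_j s(x_j)\,(\partial_ju)\,e_j.$$
By regularity and compactness, we can choose $s$ and $a>0$ so that $du(v)>0$ on $\{|u|\le a\}$. The flow of $v$ preserves each open face, and it fixes any coordinate that is close to $0$ or $1$.

Suppose $u'$ is continuous and piecewise smooth, with $|u'-u|<a$ everywhere and $du'(v)>0$ on $\{|u|\le a\}$. Then each flow line crossing this region contains exactly one zero of $u'$. The flow therefore gives a face-preserving homeomorphism from the zero set of $u'$ to $Z$.

**Step 2: collars.** Let $\rho:I\to I$ be smooth and nondecreasing, equal to $0$ on $[0,\eta]$, to $1$ on $[1-\eta,1]$, and to the identity on $[2\eta,1-2\eta]$. Let $u_1=u\circ\rho$, with $\rho$ applied to each coordinate.

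For small $\eta$, the function $\rho$ is the identity near the support of $s$. Hence $u_1\to u$ and $du_1(v)\to du(v)$ uniformly as $\eta\to0$. Fix $\eta$ so small that the flow gives a face-preserving diffeomorphism $Z_1=u_1^{-1}(0)\to Z$.

**Step 3: linearization.** Let $\kappa$ be the nearest-point retraction of $I^V$ onto the core $[\eta,1-\eta]^V$. Then $u_1=u_1\circ\kappa$. Give the core a fine Freudenthal triangulation. Pulling back by $\kappa$ subdivides $I^V$ into cells
$$\sigma\times(\text{a product of collar intervals}).\tag{1}$$

Let $u_2$ be the piecewise linear interpolant of $u_1$ on the core, composed with $\kappa$. Add an arbitrarily small constant so that it vanishes at no vertex. As the mesh tends to zero, $u_2-u_1\to0$ in $C^1$, uniformly over the cells.

Near $Z_2=u_2^{-1}(0)$, let $\Phi(x)$ be the point on the flow line of $x$ with $u_1(\Phi(x))=u_2(x)$. Then $\Phi$ preserves faces and maps $Z_2$ homeomorphically onto $Z_1$. It is smooth on each cell, and $d\Phi$ tends uniformly to the identity. For a fine mesh, the composite
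$$Z_2\cap X\to Z_1\cap X\to Z\cap X\to f^{-1}(t)$$
is therefore a cell complex with the required image.

**Step 4: its normal fans.** Let $y\in Z_2$ lie in the relative interior of a face $G$ of $X$, and suppose its normal fan has dimension at most $k$. Every top-dimensional cell at $y$ is the product of a cell of $Z_2\cap G$ with collar intervals normal to $G$. So Lemma 1(a) applies to the directions tangent to $G$. By transversality, the quotient fan is isomorphic to an old normal fan along $G$, and has $q<D$.

It remains to bound the fan within $G$. Consider first the normal fan at $y$ of the subdivision (1) of $G$. It has dimension $r\le k$, and its cones are bounded by forms $\pm dx_i$ and $dx_i-dx_j$.

The tangent space of the cell whose relative interior contains $y$ is thus described by a partition of the coordinates. Those in one block, possibly empty, vanish, and those within each other block are equal. As coordinates $z$ on the normal space, take the $x_i$ in the first block and, in each other block, the differences from one chosen member.

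The $r$ facet forms of any cone now have the form $\pm z_i$ or $z_i-z_j$. Their matrix is totally unimodular, so its inverse has entries $0,\pm1$. Hence $q\le\sqrt{2r}$.

For fixed $V$, only finitely many such fans occur, whatever the mesh. Since $d\Phi$ tends to the identity, their images under $\Phi$ have $q\le\sqrt{2k}+1<D$ once the mesh is fine.

The function $u_1\circ\Phi=u_2$ is affine and nonconstant on every cell meeting $Z_2$. Thus $Z_1$ is transverse to the image cells, and intersecting with $Z_1$ changes their normal fans only by a linear isomorphism. The same is true of the diffeomorphism $Z_1\to Z$ and of $\varphi|_G$. By Lemma 1(a), the complex is $D$-good.

**Step 5: back to cubes.** For $x\in Z_2$, let $t_w$ be the barycentric coordinates of $\kappa(x)$. The weights $t_w|u_2(w)|$ have the same total over the positive vertices as over the negative vertices.

Normalize these two groups of weights separately, and also record the collar coordinates $|x_j-\kappa(x)_j|/\eta$. This map is injective, and it takes each cell of $Z_2$ diffeomorphically onto a face of a product of two simplices and a cube. Now apply Lemma 2. ∎

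## 4. Good cubulations exist

**Theorem 4.** *Every closed $k$-manifold is the image of a $D$-good cubulation with $D=O(k^2)$.*

We may assume that $M$ is connected.

### 4.1 Grids and atlases

A *gridded manifold* $T$ is an open subset of a smooth $N$-manifold, covered by a locally finite complex of smoothly embedded unit $N$-cubes that are glued by isometries of faces.

For $\Lambda\ge1$, call $T$ **$\Lambda$-tame** if at each point there is an inner product such that
$$|e_j|\le1,\qquad|dx_j|\le\Lambda$$
in every cube containing that point. A product of any number of $\Lambda$-tame gridded manifolds is $\Lambda$-tame.

Let $\Gamma_T$ be the pseudogroup of local diffeomorphisms of $T$ that agree, locally on each cube, with an isometry of that cube onto another. A *$\Gamma_T$-atlas* on a manifold is a smooth atlas with charts in $T$ and transition maps in $\Gamma_T$.

**Lemma 5.** *Suppose $T$ is $\Lambda$-tame and $W$ has a $\Gamma_T$-atlas. Then each compact subset of $W$ has a neighbourhood covered by a $4k\Lambda$-good cubulation.*

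*Proof.* Cover the compact set by finitely many charts, with a relatively compact shrinking. Divide all cubes of $T$ into equal small cubes, so small that one meeting a shrunken chart lies in the full chart. On a small cube, a transition map is a single isometry, by connectedness. The small cubes therefore form a finite regular cell complex covering a neighbourhood of the compact set.

Take its barycentric subdivision. In centred cube coordinates, up to signs and order, a simplex has the form
$$0\le y_1\le\dots\le y_N\le b.$$
Suppose that $r\le k$ of these inequalities are equalities at a point. The corresponding forms have norm at most $2\Lambda$. To relax one equality while keeping the others, one moves at most $r$ coordinates by the same amount. So the dual generators have norm at most $r$, and $q\le2k\Lambda$. A finite simplicial complex is a subcomplex of a simplex, so Lemma 2 applies. ∎

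We shall find an atlas using the following theorem, which rests on the Gromov–Phillips theorem.

**Haefliger's theorem** [H1, H2]. *For a pseudogroup $\Gamma$ of local diffeomorphisms of an $N$-manifold, there is a classifying space $B\Gamma$ carrying a vector bundle $\nu_\Gamma$ of rank $N$. A $\Gamma$-atlas on $Y$ determines a map $Y\to B\Gamma$, natural up to homotopy, that pulls $\nu_\Gamma$ back to $TY$. Conversely, an $N$-manifold with no compact component has a $\Gamma$-atlas whenever its tangent bundle is a pullback of $\nu_\Gamma$.*

### 4.2 A grid on the universal plane bundle

**Lemma 6.** *There is a connected, $O(k)$-tame gridded manifold $B$ with $TB\cong L\oplus\mathbb R^{d}$, where $d=2k+3$ and $L$ is a plane bundle whose classifying map $B\to BO(2)$ is $(k+1)$-connected.*

*Proof.* Embed the $(k+1)$-skeleton of a large triangulated Grassmannian of planes in $\mathbb R^d$, and let $U$ be an open regular neighbourhood. Near $\overline U$, realize the tautological bundle as a smooth family of planes $L_x\subset\mathbb R^b$, with orthogonal projections $P(x)$.

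After a dilation, we may assume that $\|dP\|\le\epsilon$, with $\epsilon$ as small as we please. We may also assume that $\overline U$ is covered by a finite union $K$ of unit Freudenthal $d$-simplices on which $P$ is defined.

Order the vertices of $K$. For each vertex $w$, choose an orthonormal basis $a_w,b_w$ of $L_w$, and call the directions $\pm a_w\pm b_w$ its *diagonals*. Vertex degrees are bounded in terms of $d$. A greedy choice therefore keeps the diagonals of adjacent vertices at an angle of at least some $\delta(d)>0$. Take $\epsilon$ much smaller than $\delta(d)$.

**The triangulation.** We use the Cayley construction of mixed subdivisions [DRS]. For a simplex $\sigma=(w_0<\dots<w_m)$ and $x\in\sigma$, consider the points
$$(w_i,P(x)s)\in\sigma\times L_x,\qquad s\in\{0,\pm a_{w_i},\pm b_{w_i}\}.$$
Give $(w_i,0)$ height $-2^i$ and all other points height $0$, and take the regular subdivision.

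Its cells that project onto $\sigma$ are obtained by choosing $\xi\in L_x$ and retaining, for each $i$, those $s$ that attain
$$\max\{2^i,\ \pm\langle\xi,a_{w_i}\rangle,\ \pm\langle\xi,b_{w_i}\rangle\}.$$
The first entry corresponds to $s=0$.

Up to an error that vanishes with $\epsilon$, ties for index $i$ occur on the boundary of a square of half-side $2^i$, and on the four diagonal rays leaving its corners. The squares are strictly nested, and rays of different indices have different directions.

The top-dimensional cells therefore correspond to corners of squares, and to crossings of a ray with a side of a larger square. In the first case, three points lie over one $w_i$. In the second, two points lie over each of two vertices. In both cases every other vertex has one point over it, and the cell is a simplex.

The list of cells depends only on the order of the $w_i$ and the cyclic order of their diagonals. It is thus independent of $x$ and compatible with passing to faces of $\sigma$. We obtain a simplicial complex with vertices $(w,s)$, and a map
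$$\Psi\Big(\sum\lambda_{w,s}(w,s)\Big)=\Big(x,\ P(x)\sum\lambda_{w,s}s\Big),\qquad x=\sum\lambda_{w,s}w.$$

Over $x=\sum t_iw_i$, the map $\Psi$ is a bijection onto the polygon $\sum t_iP(x)\operatorname{conv}(\pm a_{w_i},\pm b_{w_i})$. This polygon contains the disc of radius $1/2$. Let $B$ be the open disc bundle of radius $1/2$ over $U$. It has the stated homotopy type and tangent bundle.

**The estimate.** A top-dimensional simplex has two independent vertical edges. Up to a vanishing error, their lengths lie in $[1,\sqrt2]$ and their lines meet at an angle of at least $45^\circ$. At a corner they are $\pm a_w$ and $\pm b_w$. At a crossing, one is perpendicular to $\xi$ and the other is within $45^\circ$ of $\xi$.

The barycentric coordinates $t_i$ of a Freudenthal simplex are differences of consecutive Cartesian coordinates, with the constants $0$ and $1$ at the ends. So any section $\sum t_is_i$ with $|s_i|\le1$ has derivative of norm at most $2\sqrt d$. A point of our simplex is such a section plus a combination of the two vertical edges.

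It follows that the simplex has diameter $O(\sqrt d)$, and that its barycentric coordinates $\lambda_i$ have gradients $O(\sqrt d)$. For small $\epsilon$, the same holds for its image under $d\Psi$ at any point.

Subdivide into cubes as in Lemma 2. Consider a simplex with vertices $p_i$, and a point $y$ at which $\lambda_0$ is maximal. The cube coordinates are $x_j=\lambda_j/\lambda_0$, and
$$e_j=\lambda_0(p_j-y),\qquad dx_j=(d\lambda_j-x_j\,d\lambda_0)/\lambda_0.$$
The value $\lambda_0=\max_i\lambda_i(y)$ is the same in all cubes containing $y$. Rescaling the inner product at $y$ therefore shows that the grid is $O(d)$-tame. ∎

### 4.3 Plane bundles generate all bundles

For a connected space $B$, let $\mathcal Q(B)$ be the zero component of $\Omega^\infty\Sigma^\infty B_+$. Put $B_n=B^n\times_{S_n}ES_n$, and let $B_\infty$ be the limit under adding a base point. We give $\mathbb Z\times BO$ the infinite loop structure coming from Whitney sum. A vector bundle $\zeta$ on $B$ then induces a map $\hat\zeta:\mathcal Q(B)\to BO$.

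**Barratt–Priddy–Quillen–Segal theorem** [BP, S2, MS, RW]. *The natural map $B_\infty\to\mathcal Q(B)$ is the plus construction for the commutator subgroup of $\pi_1(B)\wr S_\infty$. On $B_n$, the map $\hat\zeta$ stably classifies the Whitney sum of the $n$ permuted copies of $\zeta$.*

The next lemma is a variant of the splitting theorems of Segal [S1] and Becker [Be], with the same method of proof.

**Lemma 7.** *Let $B$ and $L$ be as in Lemma 6, and let $\zeta=L\oplus\mathbb R^e$ with $e$ even. Every map $M\to BO$ factors through $\hat\zeta$ up to homotopy.*

*Proof.* The map $\mathcal Q(B)\to\mathcal Q(BO(2))$ is $(k+1)$-connected, so we may replace $B$ by $BO(2)$.

Let $G$ be a finite Grassmannian of $2m$-planes whose tautological bundle $\gamma$ defines a $(k+1)$-connected map to $BO$. Let $G'\to G$ be the bundle of unordered orthogonal splittings of $\gamma$ into planes. Its fibre $O(2m)/(O(2)\wr S_m)$ is the quotient by the normalizer of a maximal torus, and so has Euler characteristic $1$. On $G'$, the pullback of $\gamma$ is the direct image of a plane bundle on an $m$-sheeted cover $G''$.

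The Becker–Gottlieb transfer [BG] is a stable map $G_+\to G'_+$. In any cohomology theory, pullback followed by transfer is multiplication by a stable cohomotopy class $\chi$ of $G$, whose degree is the Euler characteristic of the fibre. Here $\chi-1$ has degree zero and is therefore nilpotent. So $\chi$ is a unit.

Compose multiplication by $\chi^{-1}$, this transfer, the transfer of the finite cover, and the map $G''\to BO(2)$. The result is a stable map $\alpha:G_+\to BO(2)_+$ with $\alpha^*L=\gamma$. Thus
$$\alpha^*\zeta=\gamma+e\,\alpha^*1.$$

The class $\alpha^*1$ comes from stable cohomotopy. The positive stable stems are finite, so its reduced pullback to a sphere $S^i$, $i\ge1$, is torsion. All torsion in $\pi_i(BO)$ is killed by $2$, and $e$ is even. Hence the maps $G\to BO$ defined by $\alpha^*\zeta$ and by $\gamma$ induce the same homomorphisms on homotopy groups.

The first of these maps is therefore also $(k+1)$-connected, and every map $M\to BO$ lifts through it. By construction it factors through $\hat\zeta$, after translation to the zero component. ∎

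### 4.4 An atlas on a stabilization of $M$

**Proposition 8.** *For some $m\ge1$, the manifold $M\times\mathbb R^m$ has a $\Gamma_T$-atlas with $T$ an $O(k)$-tame gridded manifold.*

*Proof.* Choose $p\ge k+3$ with $d+p$ even, and put $\zeta=TB\oplus\mathbb R^p$.

Let $A$ be a finite acyclic 2-complex whose fundamental group maps onto the alternating group $A_5$, for example a spine of the punctured Poincaré sphere. Map $A$ to $B_\infty$ through $BS_5$. The normal closure of $A_5$ in $\pi_1(B)\wr S_\infty$ is the commutator subgroup. Coning off an acyclic space is an acyclic map, so
$$B_\infty\cup\operatorname{Cone}(A)\simeq\mathcal Q(B).$$
By Lemma 7 and compactness, the stable tangent bundle of $M$ is pulled back from $\hat\zeta$ by a map $M\to B_n\cup\operatorname{Cone}(A)$, for some $n\ge5$.

Let $\mathrm{Conf}_n\subset\mathbb R^{pn}$ be the space of $n$ distinct ordered points in $\mathbb R^p$. It is $(p-2)$-connected. Choose a ball $O\subset B$ inside an open cube, containing the base point, and put
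$$Y=(B^n\times\mathrm{Conf}_n)/S_n,\qquad Y'=(O^n\times\mathrm{Conf}_n)/S_n,\qquad N=\dim Y.$$

The maps $Y\to B_n$ and $Y'\to BS_n$ are $(p-1)$-connected. So the map from $A$ lifts to $Y'$, and the map from $M$ lifts to
$$Y^+=Y\cup\operatorname{Cone}(A).$$
The restriction of $\hat\zeta$ to $Y$ is the stable class of $TY$. Since $A$ is acyclic, $Y^+/Y=\Sigma A$ is contractible, and a stable bundle on $Y^+$ is determined by its restriction to $Y$. We conclude:

$$\text{any stable bundle on }Y^+\text{ that extends }TY\text{ pulls back to }TM.\tag{2}$$

**The model.** We need one more gridded manifold. Take unit vectors $f_1,f_2,f_3$ in the plane with sum zero. The three rhombi spanned by pairs of them form a hexagon. Let $\Theta$ be its interior.

Unfolded along $f_1$, two adjacent squares are parametrized by
$$(x,y)\mapsto(y-|x|/2)f_1+x(f_2-f_3)/2,\qquad(x,y)\in[-1,1]\times I.$$
Replace $|x|$ by $(1-\beta)|x|$, where $\beta$ is a bump function equal to $1$ near $(0,1/2)$. Choose its support in a rectangle so thin that $|x\,\partial_y\beta|<1$. Do the same along $f_2$ and $f_3$.

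The squares remain smoothly embedded, and the unfolded coordinates are now smooth across the midpoints of the three edges. This grid is tame with an absolute constant. Put
$$T=(B^n\times\mathbb R^{pn})\ \sqcup\ \mathbb R^N\ \sqcup\ (\Theta\times\mathbb R^{N-2}),\qquad\Gamma=\Gamma_T,$$
with unit grids on the Euclidean factors. Then $T$ is $O(k)$-tame, however large $n$ is. Permutations of factors lie in $\Gamma$, so $Y$ has a $\Gamma$-atlas and a classifying map $Y\to B\Gamma$.

**Extension to $Y^+$.** Let $H$ be the symmetry group of the unit grid in $\mathbb R^N$. The pseudogroup it generates has classifying space $BH$, and its inclusion in $\Gamma$ gives a homomorphism $\vartheta:H\to\pi_1(B\Gamma)$. For an atlas with charts in $\mathbb R^N$ and transitions in $H$, the classifying map sends a loop to $\vartheta$ of its holonomy.

Take a loop around the centre of $\Theta$ that crosses the edges at their midpoints. It has a neighbourhood in $\Theta\times\mathbb R^{N-2}$ with such an atlas. Its holonomy is a quarter turn about a lattice point, in a coordinate plane. The loop is contractible in $\Theta\times\mathbb R^{N-2}$, so $\vartheta$ kills this quarter turn.

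Hence $\vartheta$ kills all conjugates of the quarter turn. The group these generate contains every even permutation of the coordinates.

Cube coordinates on $O$ give $Y'$ an atlas with transitions in $H$. The holonomy of an element of $A_5\subset S_n=\pi_1(Y')$ is an even permutation of coordinates. So $A\to B\Gamma$ is trivial on $\pi_1$. It is then null-homotopic, because $H^2(A;\pi_2B\Gamma)=0$.

The classifying map of $Y$ therefore extends to $Y^+$. By (2), the composite $M\to Y^+\to B\Gamma$ pulls $\nu_\Gamma$ back to a bundle stably isomorphic to $TM$. As $N>k$, this bundle is isomorphic to $TM\oplus\mathbb R^{N-k}$. Haefliger's theorem gives the atlas on $M\times\mathbb R^{N-k}$. ∎

*Proof of Theorem 4.* By Proposition 8 and Lemma 5, a neighbourhood of $M\times\{0\}$ in $M\times\mathbb R^m$ is covered by a $D$-good cubulation with $4k\le D=O(k^2)$. Apply Proposition 3 to the last coordinate, at a value close to zero. This gives the same statement for $m-1$, with the same $D$. Repeat until $m=0$. ∎

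## 5. Meshing a cube along a field of frames

**Proposition 9.** *Let $E(x)$ be a continuous field of symmetric positive definite matrices on $I^V$. Suppose that, for each $j$, the off-diagonal entries of row $j$ vanish near the facets $x_j=0$ and $x_j=1$.*

*Then for all small $h$ there is a linear triangulation of $I^V$ with the following property. If $\sigma$ is a $k$-simplex lying in a $k$-dimensional face and $x\in\sigma$, then $E(x)^{-1}\sigma$ has diameter at most $4\sqrt k\,h$ and altitudes at least $h/(7\sqrt k)$.*

We tile by small boxes and take a dual complex. Duals of box tilings were studied by Edelsbrunner and Kerber [EK]. The use of large boxes with well-separated parallel walls resembles the marker regions of Gao and Jackson [GJ].

### 5.1 The local model

A *fibred tiling* of $\mathbb R^V$ is given by:

- a subset $S\subset V$ and a translate of the unit grid in $\mathbb R^S$;
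- for each cube $\omega$ of that grid and each $j\notin S$, a division of $\mathbb R$ into intervals with lengths in $[1,3]$.

Its tiles are the products of a cube $\omega$ with one of its intervals for each $j\notin S$. Write $[l_j(p),r_j(p)]$ for the $j$th interval of a tile $p$, and define
$$p\preceq p'\iff l_j(p')\le r_j(p)\ \text{ and }\ l_j(p)<r_j(p')\quad\text{for all }j\in V.\tag{3}$$
A *chain* is a sequence of distinct tiles $p_0,\dots,p_m$ with $p_i\preceq p_{i'}$ for all $i<i'$.

**Lemma 10.** *The simplices spanned by the centres of chains triangulate $\mathbb R^V$. An $m$-simplex of this triangulation whose vertices vary in only $m$ coordinates has diameter at most $3\sqrt m$ and altitudes at least $1/(6\sqrt m)$.*

*Proof.* If $S=V$, this is Freudenthal's triangulation.

Next suppose $V\setminus S=\{j\}$, and fix a simplex $\sigma=(\omega_0,\dots,\omega_s)$ of the triangulation of $\mathbb R^S$. Sweep upward through the division points of all the $\omega_i$, breaking ties by taking larger $i$ first.

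At each stage there is one current interval over each $\omega_i$, and their centres span the graph of an affine function on $\sigma$. Passing a division point raises one vertex, and the region between the old and new graphs is a simplex. These simplices triangulate $\sigma\times\mathbb R$, compatibly with the faces of $\sigma$. Condition (3) says exactly that the intervals in a chain are all current at one stage or during one move. This proves the first claim in this case.

In general, represent a point of the abstract complex of chains by a step function on $(0,1)$. The function runs through the tiles of a chain in order, for times equal to the barycentric coordinates. The position of the point is the integral of the centres.

Since (3) is defined coordinatewise, such a function is the same as a collection of step functions for the tilings of $\mathbb R^{S\cup\{j\}}$, $j\notin S$, with a common projection to $\mathbb R^S$. Given $x\in\mathbb R^V$, the previous case supplies exactly one function for each $j$ with the required position. Their projections agree, by uniqueness in $\mathbb R^S$. So the complex maps bijectively onto $\mathbb R^V$.

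For the estimate, suppose that $s$ of the $m$ varying coordinates lie in $S$. Call a step $p_{i-1}\to p_i$ *vertical* if it keeps $\omega$ fixed. Along a chain, each coordinate in $S$ changes at most once, and each other coordinate changes in at most one vertical step.

There are $m$ steps in all. So exactly $s$ are nonvertical, each changing one coordinate in $S$, and exactly $m-s$ are vertical, each changing one coordinate. After reordering, the matrix of steps and its inverse are
$$\begin{pmatrix}1&0\\ P&\Delta\end{pmatrix},\qquad\begin{pmatrix}1&0\\-\Delta^{-1}P&\Delta^{-1}\end{pmatrix}.$$
Here $\Delta$ is diagonal with entries in $[1,3]$, and $|P_{ij}|\le3$.

The rows of the inverse have norm at most $3\sqrt m$. The gradient of each barycentric coordinate is, up to sign, a row or a difference of two rows. This gives the altitude bound. Tiles in a chain intersect, so their centres differ by at most $3$ in each coordinate. This gives the diameter bound. ∎

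### 5.2 Proof of Proposition 9

Extend $E$ to $\mathbb R^V$ by the nearest-point retraction onto $I^V$, and dilate space by $1/h$. Each point $a$ now has a chart
$$\xi^a(x)=E(ha)^{-1}(x-a).$$
By uniform continuity, for points within a bounded distance of one another,
$$\xi^a(x)=\xi^b(x)+\xi^a(b)+o(1).\tag{4}$$
Here and below, $o(1)$ is uniform as $h\to0$, with $V$ and $E$ fixed.

Measure the distance between $a$ and $b$ by $\max\{\|\xi^a(b)\|_\infty,\|\xi^b(a)\|_\infty\}$. A *$j$-plane* of $a$ is a level set of $\xi^a_j$. By (4), the heights of $j$-planes of nearby points can be compared up to $o(1)$. The hypothesis on $E$ makes the boundary hyperplanes $x_j=0$ and $x_j=1/h$ exact $j$-planes of all nearby points.

**Walls.** Put $n_0=100^{|V|}$ and $R=2000n_0$. Choose and enumerate a maximal $R$-separated set of *sites*. At most $n_0$ sites lie within $30R$ of any point.

Declare the plane at height $1/2$ above each boundary hyperplane to be a *wall*. In each nearby chart, place it at exactly that height.

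For each site $a$ in turn, choose a coordinate box $B_a$ in the chart $\xi^a$. Its bounding $j$-planes, also called walls, have heights in $[-3R,-2R]$ and $[2R,3R]$. Choose them at least $200$ away from the parallel boundary walls, and from the parallel walls of earlier sites within $30R$. This excludes a total length of at most $400(2n_0+1)<R$, so the choice is possible. The boxes cover space.

**Cuts.** Divide each $B_a$ by $j$-planes of $a$, for every $j$, as follows.

First, for each wall $w$ of the boundary or of a site within $8R$ of $a$, make cuts at the heights $w+i$, for integers $|i|\le50$, wherever these meet $B_a$. Give such a cut the label $(w,i)$. Distinct blocks of cuts are at least $99$ apart.

Then, box by box, fill the gaps with further cuts at spacings in $[3/2,5/2]$, each with its own new label. Starting from nearly equal spacings close to $2$, each such cut is free to move in an interval of length $1/5$. So we can keep it at least $\delta=1/(20n_0)$ away from all existing parallel cuts of sites within $8R$.

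For sites within $8R$ of each other, parallel cuts with equal labels now have the same height up to $o(1)$. Those with different labels differ in height by at least $\delta/2$.

**The complex.** A *tile* is a cell of the division of some $B_a$ whose centre lies in no earlier box. Define $\preceq$ by (3), treating cuts with equal labels as equal. Tiles of sites more than $8R$ apart are unrelated. Take the simplices spanned by the centres of chains.

Fix any point $z$, and consider the $\ell^\infty$ ball of radius $20$ in the chart $\xi^z$. The boxes meeting it have sites within $8R$ of one another.

Move their walls and cuts by $o(1)$ so that they become coordinate planes of $\xi^z$, equal labels have equal heights, and each block has spacing exactly $1$. Near $z$, this changes neither the list of tiles nor the relation $\preceq$. Indeed, centres stay at least $1/2-o(1)$ from the walls, and distinct labels stay separated.

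Let $S$ be the set of $j$ for which a $j$-wall, of one of these boxes or of the boundary, has height in $[-20,20]$. For $j\in S$, all these boxes use the same unit grid in that range. Within the ball, the first box containing a point depends only on the unit cube containing its $S$-coordinates. Hence the tiles with centres in the ball of radius $15$ belong to a fibred tiling.

By Lemma 10, their chains triangulate a region containing the ball of radius $10$. Moving the vertices back to their true positions defines a piecewise affine map. The model simplices are uniformly thick, so this map and its derivative are within $o(1)$ of the identity. It is therefore injective on that convex ball, and its image contains the unit ball.

Every simplex of our complex that meets the unit ball arises in this way. Since $z$ was arbitrary, the complex triangulates $\mathbb R^V$.

Near a boundary hyperplane, all tiles use the grid of its wall. Their centres lie either exactly on the hyperplane or at least one layer away from it, and no chain has centres strictly on both sides. Thus the dilated cube and all its faces are subcomplexes.

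Finally, let $\sigma$ be a $k$-simplex in a $k$-face, and take $z\in\sigma$. Then $\xi^z(\sigma)$ is within $o(1)$ of a model simplex whose vertices vary in only $k$ coordinates. Lemma 10 gives the stated bounds after undoing the dilation. ∎

## 6. Proof of Theorem A

Let $\varphi:X\to M$ be given by Theorem 4. Since $\dim M=k$, every normal fan has $q<D$. We first make the given metric witness this.

**Lemma 11.** *After composing $\varphi$ with a diffeomorphism of $M$, we have, in every $k$-cube,*
$$|e_j|_g\,|dx_j|_g<D\quad\text{wherever }x_j\in\{0,1\}.\tag{5}$$

*Proof.* The set of points at which (5) holds is open. Suppose it contains the $(r-1)$-skeleton, where $0\le r<k$, and let $F$ be an open $r$-face.

Call a metric on the normal bundle $TM/TF$ *admissible* at a point if it gives $|v_i||v_i^*|<D$ throughout the normal fan. The quotient metric $\bar g$ is admissible wherever (5) holds. In particular, it is admissible outside a compact subset of $F$.

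By goodness and continuity, every point of $F$ has a neighbourhood with an admissible smooth metric. Patch in finitely many of these, one at a time, using Lemma 1(b) with $s$ a cutoff function. This gives an everywhere admissible metric $\bar g'$. There is a compact set $F_0\subset F$ outside which $\bar g'=\bar g$ and (5) holds.

On the $g$-orthogonal splitting $TF\oplus TF^\perp$, put $g'=g|_{TF}\oplus\lambda\bar g'$, where $\lambda\ge1$ is a smooth function. For $e_j$ normal to $F$, write $e_j^\top$ for its tangential part and $\bar e_j$ for its class in the quotient. Then
$$|e_j|_{g'}^2\,|dx_j|_{g'}^2=\big(\lambda^{-1}|e_j^\top|_g^2+|\bar e_j|_{\bar g'}^2\big)\,|dx_j|_{\bar g'}^2.$$
Choose $\lambda$ large on $F_0$ and equal to $1$ outside a larger compact set. Then $g'$ satisfies (5) along all of $F$.

Write $g'=g(S\cdot,S\cdot)$, where $S$ is positive, self-adjoint and the identity on $TF$. It is the identity on all of $TM$ outside a compact subset of $F$.

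In a thin tubular neighbourhood of $F$, take the fibrewise linear vector field $\log S$ and cut it off. Its time-one map $\psi$ fixes $F$ and has derivative $S$ there, so $\psi^*g=g'$ along $F$. Its support can be chosen to miss the rest of the $r$-skeleton. Replace $\varphi$ by $\psi\circ\varphi$, treat each $r$-face in turn, and continue by induction. ∎

**Making the corners orthogonal.** Choose a continuous $\rho:I\to I$ equal to $1$ near the endpoints. Take its support so close to them that $|e_j|_g|dx_j|_g<D$ whenever $\rho(x_j)>0$.

On each $k$-cube, let $G$ be the matrix of $\varphi^*g$. Define $G'$ by keeping the diagonal entries and putting
$$G'_{ij}=(1-\rho(x_i))(1-\rho(x_j))\,G_{ij}\qquad(i\ne j).\tag{6}$$

Let $J$ be a random set of indices that contains each $j$ independently with probability $\rho(x_j)$. Then $G'$ is the expectation of the quadratic form
$$|y|_J^2=\Big|y-\sum_{j\in J}y_je_j\Big|_g^2+\sum_{j\in J}|y_je_j|_g^2.$$
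At most $k$ of these terms are nonzero, and $|y_je_j|_g\le D|y|_g$ for $j\in J$. Hence
$$k^{-1/2}|y|_g\le|y|_{G'}\le3kD\,|y|_g.\tag{7}$$

**Extending to the ambient cube.** Recall that $X\subset I^V$. Extend each off-diagonal entry $G'_{ij}$ by zero to the cubes of $X$ in which $x_i$ or $x_j$ is constant. By (6), the result is continuous on $X$. Extend each diagonal entry to a positive continuous function on $X$.

This gives a continuous field of positive definite $V\times V$ matrices on $X$. Extend it to $I^V$ by applying Tietze's theorem to its logarithm.

Now apply the operation (6) once more, with a cutoff that equals $1$ near the endpoints and is supported where $\rho=1$. This changes nothing on $X$, and it makes $E=(G')^{-1/2}$ satisfy the hypothesis of Proposition 9.

**Conclusion.** Restrict the triangulation of Proposition 9 to $X$. On each $k$-cube, $|E^{-1}y|=|y|_{G'}$. By (7), every $k$-simplex has $g$-diameter at most $4kh$ and $g$-altitudes at least $h/(21k^{3/2}D)$.

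The ratio of these bounds is $84k^{5/2}D=O(k^{9/2})$. Replacing $h$ by $h/(4k)$ proves Theorem A. ∎

## 7. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Choose a smooth function $\ell$ with $\mathrm{lfs}/4\le\ell\le\mathrm{lfs}/2$. Apply Theorem A, with $h=\varepsilon$, to the induced metric divided by $\ell^2$.

The triangulations constructed are linear subdivisions of one fixed cubulation $\varphi:X\to M$. Their mesh tends to zero and their aspect ratios stay bounded. Let $\varphi_\varepsilon$ be the map that is affine on each simplex and agrees with $\varphi$ at the vertices.

Then $\varphi_\varepsilon\to\varphi$ in $C^1$, uniformly over the simplices [Mu, §9], and the same holds for $\nu\circ\varphi_\varepsilon$. Sufficiently close piecewise $C^1$ approximations of a smooth embedding of a complex are embeddings [Mu, §8]. So $\varphi_\varepsilon(X)$ is an embedded complex. By invariance of domain, $\nu$ maps it homeomorphically onto $M$.

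Statement 1 follows from Theorem A and the $C^1$ convergence.

For statement 2, Jung's theorem encloses $\sigma$ in a ball of radius $r\le\varepsilon\,\mathrm{lfs}(v)/\sqrt2$. The Surface Interpolation Lemma of [KS] gives $|x-\nu(x)|\le r^2/\mathrm{lfs}(\nu(x))$ whenever $r<\mathrm{lfs}(\nu(x))$. Since $\mathrm{lfs}(\nu(x))\ge(1-2\varepsilon)\,\mathrm{lfs}(v)$, the statement follows.

For statement 3, let $p_1,\dots,p_k$ be the other vertices of $\sigma$, and let $a$ be its smallest altitude. The open balls of radius $\mathrm{lfs}(v)$ tangent to $M$ at $v$ miss $M$. So each $p_i$ lies within $\varepsilon^2\mathrm{lfs}(v)/2$ of the tangent space at $v$.

A unit vector parallel to $\sigma$ has the form $\sum t_i(p_i-v)$ with $|t_i|\le1/a$. Therefore
$$\sin\angle(\operatorname{aff}\sigma,T_vM)\le\frac{k\,\varepsilon^2\,\mathrm{lfs}(v)}{2a}=O(k^6\varepsilon).$$
The normal curvatures of $M$ are at most $1/\mathrm{lfs}$, so $\angle(T_vM,T_{\nu(x)}M)=O(\varepsilon)$. This proves statement 3.

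A $k$-simplex with all altitudes at least $a$ has volume at least $a^k/k!$. In the rescaled metric, each simplex thus has volume at least $(\varepsilon/(Ck^5))^k/k!$, while $M$ has volume at most $4^k\int_M\mathrm{lfs}^{-k}$. Statement 4 follows. ∎

*Proof of Corollary C.* For the upper bound, take $\varepsilon=\theta/(Ck^6)$ in Theorem B.

For the lower bound, consider the unit sphere $S^k\subset\mathbb R^{k+1}$, on which $\mathrm{lfs}=1$, and let $\theta\le\pi/4$. If an inscribed simplex has normal error at most $\theta$, its vertices lie within angle $\theta$ of one of its unit normals $n$.

Project it centrally to the tangent plane at $n$. The image is a simplex of diameter at most $2\tan\theta$, which has volume at most $(2\tan\theta)^k/k!$ by Hadamard's inequality. Projecting back to the sphere does not increase volume. Covering the sphere therefore takes at least
$$\frac{k!}{(2\tan\theta)^k}\operatorname{vol}(S^k)\ge(ck/\theta)^k\operatorname{vol}(S^k)$$
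simplices. ∎
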